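\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mt}{\tilde{\mathcal{M}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\IE}{\mathbf{E}}
\newcommand{\IT}{\mathbf{T}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert #1\Bigr\rVert}
\newcommand{\rnorm}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

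\begin{document}

\title[Noncrossing Pairings and Noncommutative Martingales]
{Noncrossing Pairings and Noncommutative Martingales:
Unconditional Convergence in $L^1$ and Decoupling Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Noncommutative martingales, Hardy space, decoupling, trace class,
noncrossing partitions, Khinchin inequality}
\subjclass{Primary 46L53, Secondary 46L52, 60G42, 46B09}

\begin{abstract}
A classical martingale lies in the Hardy space $H^1$ if and only if the series of
its differences converges unconditionally in $L^1$. We prove that this remains true
for the noncommutative Hardy space of Pisier and Xu. We also prove that
noncommutative $L^p$-spaces with $0<p\le1$, and in particular the trace class,
satisfy the decoupling inequality for tangent sequences. Both results rest on a
comparison of $p$-th moments which holds with constant $3$ for all $0<p\le2$.
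It is obtained from a time-ordered version of the equation for the generating
function of noncrossing pairings.
\end{abstract}

\maketitle
\tableofcontents

By the inequalities of Khinchin and Davis \cite{Dav70}, a classical martingale has
an integrable square function exactly when the series $\sum d_n$ of its differences
converges unconditionally in $L^1$. A noncommutative martingale has two square
functions, a row and a column. Pisier and Xu \cite{PX97} defined the Hardy space
$H^p$, $1\le p<2$, by splitting a martingale into \emph{two martingales}, one measured
by each square function, and they proved that $H^p=L^p$ for $p>1$. Much is known at
the endpoint $p=1$, for instance the duality with $BMO$ \cite{PX97}, weak type
inequalities \cite{Ran02,Ran05}, the Davis decomposition \cite{Per09} and the
L\'epingle--Yor inequality \cite{Qiu14}.

Does unconditional convergence in $L^1$ still characterize $H^1$?

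It is necessary by \cite{PX97}. In the other direction, the Khinchin inequality of
Lust-Piquard and Pisier \cite{LPP91} does provide a splitting $d_n=a_n+b_n$ with
integrable row and column square functions. But $a_n$ and $b_n$ depend on the whole
sequence, including its future. For $p>1$ this is repaired with Stein's inequality,
which fails for $p=1$.

The same obstacle appears for classical random variables with values in a
noncommutative $L^1$-space. The \emph{decoupling inequality} \cite{Hit88,KW92} bounds
the sum of an adapted sequence by the sum of conditionally independent copies of its
terms, and it is the basis of stochastic integration in Banach spaces. It holds in UMD
spaces \cite{McC89} and passes to Bochner spaces, so it holds in commutative $L^1$
\cite{CV07,CV11}. This does not cover the trace class, which lacks even the analytic
UMD property \cite{HP89}. For noncommutative tangent sequences, inequalities are
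known in the range $p\ge2$ \cite{JX03,JOW18}.

To the best of our knowledge both endpoint problems have been open. We settle both in
the affirmative.

The method has a parallel in Lehner's paper on De~Finetti's theorem \cite{Leh06}, which deals
with neither problem. There interchangeable random variables are compared with
variables which are free with amalgamation, and the decisive Khinchin-type inequality is
obtained for all exponents at once, from the functional equation which the noncrossing
partitions impose on a generating function. Our recursion resembles the corresponding equation for
noncrossing pairings, but admits only those pairings in which inner pairs come earlier in time
than outer pairs. The solution is then adapted, and we show that it still determines the
$L^p$-norms, $p<2$, up to a constant. Interchangeable copies in an amalgamated free
product reduce general martingales to symmetric ones.

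Here is a plan of the paper.

Section~\ref{sec:prelim} contains definitions, a few lemmas and the statement of the
results.

In Section~\ref{sec:lemma} we show that the time-ordered generating function is a lower
bound for randomized sums.

In Section~\ref{sec:Lp} we show that it is an upper bound for symmetric martingales, and
deduce the $L^p$-inequality.

In Section~\ref{sec:adapted} we construct an adapted splitting into a row and a column
and complete the description of $H^1$.

The appendix treats decoupling for random variables with values in noncommutative
$L^p$-spaces.

\section{Preliminaries and statement of main results}
\label{sec:prelim}

\subsection{Martingales and square functions}

Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$.
We write $\abs{x}^2=x^*x$ and $\norm{x}_p^p=\tau(\abs{x}^p)$. For $p\le1$ the function
$\norm{\cdot}_p^p$ is subadditive on $L^p(\M)$. We fix a filtration
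$\M_0\subseteq\M_1\subseteq\dots\subseteq\M$ by von Neumann subalgebras, with trace
preserving conditional expectations $E_n$.

Unless stated otherwise, sequences $x=(x_1,\dots,x_N)$ are finite. A sequence is
\emph{adapted} if $x_n\in L^p(\M_n)$ for every $n$. It is a \emph{martingale difference
sequence} if moreover $p\ge1$ and $E_{n-1}x_n=0$. We put
$$
\norm{x}_{r,p}=\Norm{\Bigl(\sum x_nx_n^*\Bigr)^{1/2}}_p,\qquad
\norm{x}_{c,p}=\Norm{\Bigl(\sum x_n^*x_n\Bigr)^{1/2}}_p,
$$
and, with $dz$ denoting normalized Haar measure,
$$
\rnorm{x}_p^p=\int_{\IT^N}\Norm{\sum z_nx_n}_p^p\,dz .
$$
For $p\le2$ the concavity of $A\mapsto\tau(A^{p/2})$ gives
\begin{equation}\label{eq:easy}
\rnorm{x}_p\le\min\{\norm{x}_{r,p},\norm{x}_{c,p}\}.
\end{equation}
If $\eps_n$ are independent symmetric signs and $p\le1$, then
\begin{equation}\label{eq:signs}
\rnorm{x}_p^p\le\frac{2}{2^p-1}\,\IE\Norm{\sum\eps_nx_n}_p^p .
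\end{equation}
To see this, replace $z_n$ by $z_n\eps_n$, expand the real and imaginary parts of $z_n$
in the form $\sum_{j\ge1}\pm2^{-j}$, and use subadditivity.

\begin{Definition}[\cite{PX97}]
For a martingale difference sequence $d$ let
$$
\norm{d}_{H^1}=\inf\{\norm{a}_{r,1}+\norm{b}_{c,1}\},
$$
where the infimum is taken over all \emph{martingale difference sequences} $a,b$ with
$d=a+b$. The Hardy space $H^1$ of martingales starting at zero is the completion of the
finite martingales in this norm.
\end{Definition}

\subsection{Interchangeable random variables}

\begin{Definition}
Two elements $x,y\in L^p(\M)$ are \emph{interchangeable over} a von Neumann subalgebra
$\B$ if there is a trace preserving isomorphism between two von Neumann subalgebras
containing $\B$ which fixes $\B$ pointwise and whose extension to $L^p$ maps $x$ to $y$.
Two adapted sequences $d$ and $e$ are \emph{tangent} if $d_n$ and $e_n$ are
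interchangeable over $\M_{n-1}$ for every $n$. An adapted sequence $d$ is
\emph{conditionally symmetric} if it is tangent to $-d$.
\end{Definition}

For bounded elements this says that $x$ and $y$ have the same mixed $*$-moments with
the elements of $\B$.

\begin{Example}\label{ex:classical}
Let $\M_n=L^\infty(\Omega,\F_n)\bar\otimes\N$ for a classical filtration $(\F_n)$ and a
tracial von Neumann algebra $\N$. If the $L^p(\N)$-valued random variables $d_n$ and
$e_n$ have the same conditional law given $\F_{n-1}$, then they are interchangeable over
$\M_{n-1}$. The isomorphism is $F(\omega,d_n)\mapsto F(\omega,e_n)$, with $F$ measurable for
$\F_{n-1}$ in the first variable, tensored with the identity of $\N$.
\end{Example}

\begin{Example}\label{ex:rotate}
If $d$ is adapted, then $(z_nd_n)$ is conditionally symmetric for the filtration
$L^\infty(\IT^n)\bar\otimes\M_n$. If $d$ and $e$ are tangent, then so are $(z_nd_n)$ and
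$(z_ne_n)$.
\end{Example}

The next lemma replaces the classical symmetrization by a conditionally independent
copy, cf.\ \cite{KW92}.

\begin{Lemma}\label{lem:copies}
Let $d$ be a martingale difference sequence in $L^p(\M)$, $p\ge1$, and assume that
$\M=\M_N$. There are a tracial extension $\Mt$ of $\M$, a filtration
$\Mt_n\supseteq\M_n$ of $\Mt$ and a sequence $d'$ with the following properties.
\begin{enumerate}[(a)]
\item For the filtration $(\Mt_n)$, the sequence $d'$ is tangent to $d$, and $d-d'$ is
conditionally symmetric.
\item The conditional expectation $E$ onto $\M$ maps $L^p(\Mt_n)$ into $L^p(\M_n)$, and
$Ed'_n=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\Mt_0=\M_0$ and define inductively the tracial amalgamated free products
$$
\Mt_n=\Mt_{n-1}*_{\M_{n-1}}\M_n*_{\M_{n-1}}\M_n',
$$
where $\M_n'$ is a second copy of $\M_n$. Let $\Mt=\Mt_N$ and let $d_n'$ be the copy of
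$d_n$ in $L^p(\M_n')$. The automorphism of $\Mt_n$ which exchanges the last two factors
fixes $\Mt_{n-1}$ and exchanges $d_n$ with $d_n'$. This proves (a).

Denote also by $E_m$ the conditional expectation from $\Mt$ onto $\M_m$. By freeness
with amalgamation, $E_my=E_{m-1}y$ whenever $y$ lies in $\Mt_{m-1}$ or in $\M_m'$. For
$y\in\Mt_n$ we get $Ey=E_Ny=E_{N-1}y=\dots=E_ny$. These identities extend to $L^p$, and
in particular $Ed_n'=E_nd_n'=E_{n-1}d_n'=0$.
\end{proof}

\subsection{The logarithmic determinant}

In this subsection all operators are bounded. For positive invertible $A$ let
$L(A)=\tau(\log A)$. This is the logarithm of the Fuglede--Kadison determinant
\cite{FK52}, so that $L(C^*AC)=L(A)+L(C^*C)$ for invertible $C$. The function $L$ is
increasing and concave. For $B\ge0$ we put
\begin{equation}\label{eq:delta}
\delta(A,B)=L(A+B)-L(A)=L(1+A^{-1/2}BA^{-1/2})=L(1+B^{1/2}A^{-1}B^{1/2}).
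\end{equation}
Thus $\delta(A,B)$ is increasing and concave in $B$, decreasing in $A$, and unchanged if
$A,B$ are replaced by $C^*AC,C^*BC$. Moreover
\begin{equation}\label{eq:subadd}
\delta(A,B+B')=\delta(A,B)+\delta(A+B,B')\le\delta(A,B)+\delta(A,B').
\end{equation}

Our generating function for the moments of $\abs{x}^2$ is
$$
c(x)=L(1+x^*x)=L(1+xx^*).
$$
By the spectral theorem it determines the $L^p$-norms through the formula
\begin{equation}\label{eq:mellin}
\int_0^\infty c(x/t)\,t^{p-1}\,dt=\frac{\pi}{p\sin(\pi p/2)}\,\norm{x}_p^p,
\qquad 0<p<2 .
\end{equation}
For $V,W\ge1$ we also need the weighted version
\begin{equation}\label{eq:weighted}
c(x;V,W)=c(V^{-1/2}xW^{-1/2})=\delta(V,xW^{-1}x^*)=\delta(W,x^*V^{-1}x).
\end{equation}

\begin{Lemma}\label{lem:det}
Let $x,y\in\M$ and $V,W\ge1$.
\begin{enumerate}[(a)]
\item $c(x;V,W)$ is decreasing in $V$ and in $W$.
\item $c(x)\le c(x;V,W)+L(V)+L(W)$.
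\item $\frac12c(y+x;V,W)+\frac12c(y-x;V,W)\le c(y;V,W)+c(x;V,W)$.
\item The function $\zeta\mapsto c(y+\zeta x)$ is subharmonic on the complex plane.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) is clear from \eqref{eq:weighted}. The right hand side of (b) equals
$$
L(V+xW^{-1}x^*)+L(W)=L(W+x^*V^{-1}x)+L(V).
$$
The first expression is increasing in $V$, the second is increasing in $W$, and the value
at $V=W=1$ is $c(x)$. By concavity the left hand side of (c) is at most
$\delta(V,yW^{-1}y^*+xW^{-1}x^*)$, and \eqref{eq:subadd} applies. Part (d) is due to Brown
\cite{Bro86}: with $u=y+\zeta x$ one computes
\[
\partial_{\bar\zeta}\partial_\zeta\,c(u)
=\partial_{\bar\zeta}\,\tau\bigl((1+u^*u)^{-1}u^*x\bigr)
=\tau\bigl((1+u^*u)^{-1}x^*(1+uu^*)^{-1}x\bigr)\ge0 .\qedhere
\]
\end{proof}

\subsection{Noncrossing pairings in time order}

We first describe a free analogue of the next definition; this paragraph is not needed in the
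proofs. Let $X=\sum x_n\otimes s_n$ with free circular elements $s_n$. The summands are
free with amalgamation over $\M$, and only noncrossing pairings contribute to the
$\M$-valued moments of $X$. By the moment-cumulant formula \cite{Spe98}, the conditional
expectations $V^{-1}$ and $W^{-1}$ of $(1+XX^*)^{-1}$ and $(1+X^*X)^{-1}$ satisfy
$$
V=1+\sum x_nW^{-1}x_n^*,\qquad W=1+\sum x_n^*V^{-1}x_n .
$$
In these equations the $n$-th term involves the entire sequence. We let it involve only
the past.

\begin{Definition}\label{def:weights}
The \emph{weights} of a sequence $x$ in $\M$ are given by $V_0=W_0=1$ and
$$
V_n=V_{n-1}+x_nW_{n-1}^{-1}x_n^*,\qquad W_n=W_{n-1}+x_n^*V_{n-1}^{-1}x_n .
$$
By \eqref{eq:weighted} the sequences $L(V_n)$ and $L(W_n)$ have the same increments, and we put
\begin{equation}\label{eq:Gamma}
\Gamma(x)=L(V_N)=L(W_N)=\sum_{n=1}^Nc(x_n;V_{n-1},W_{n-1}).
\end{equation}
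\end{Definition}

The weights increase with $n$. The operators $V_n$ and $W_n$ lie in the von Neumann algebra
generated by $x_1,\dots,x_n$, and they do not change when $x_n$ is replaced by $-x_n$.

\begin{Remark}
The power series of $V_N^{-1}$ is a signed sum over noncrossing pairings whose pairs
carry labels in $\{1,\dots,N\}$, each pair having a smaller label than the pairs which
enclose it. Such labelings are familiar from monotone independence \cite{Mur01}. With a
single weight, the telescoping of determinants in \eqref{eq:Gamma} is a standard device in
sequential regression, see \cite[Chapter~11]{CBL06}. Raising both weights at once imitates the
greedy algorithm for vertex covers, which takes both ends of every uncovered edge.
\end{Remark}

\subsection{Statement of main results}

\begin{Theorem}\label{thm:main}
Every martingale difference sequence $d$ in $L^1(\M)$ satisfies
$$
\frac1{12}\max_{\eps_n=\pm1}\Norm{\sum\eps_nd_n}_1
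\le\rnorm{d}_1\le\norm{d}_{H^1}\le176\pi\,\rnorm{d}_1
\le352\pi\,\IE\Norm{\sum\eps_nd_n}_1 .
$$
Consequently an infinite martingale belongs to $H^1$ if and only if the series of its
differences converges unconditionally in $L^1(\M)$.
\end{Theorem}

\begin{Theorem}\label{thm:tangent}
Let $0<p\le2$ and let $d$ and $e$ be tangent sequences in $L^p(\M)$. Then
$\rnorm{d}_p^p\le3\rnorm{e}_p^p$. If $d$ is conditionally symmetric, then also
$$
\Norm{\sum d_n}_p^p\le3\,\rnorm{e}_p^p .
$$
\end{Theorem}

The resulting decoupling inequality for the trace class is stated as
Theorem~\ref{thm:decoupling}. We have not tried to optimize any of the constants.

\section{A Subharmonicity Lemma}
\label{sec:lemma}

The following lemma removes the \emph{first} term from a randomized sum, at the price of
one step of the recursion.

\begin{Lemma}\label{lem:step}
Let $x,y\in\M$ and $V,W\ge1$, and put $V_+=V+xW^{-1}x^*$ and $W_+=W+x^*V^{-1}x$. Then
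$$
\int_\IT c(y+zx;V,W)\,dz\ge c(x;V,W)+c(y;V_+,W_+).
$$
\end{Lemma}

\begin{proof}
Put $g=V^{-1/2}xW^{-1/2}$, $h=V^{-1/2}yW^{-1/2}$, $S=1+g^*g$ and $T=1+gg^*$. Since
$gS^{-1}g^*+T^{-1}=1$, we have for $\abs{z}=1$
\begin{equation}\label{eq:square}
\begin{aligned}
1+\abs{h+zg}^2&=S+\bar zg^*h+zh^*g+h^*h\\
&=\abs{S^{1/2}+\bar zS^{-1/2}g^*h}^2+h^*T^{-1}h .
\end{aligned}
\end{equation}
Let $\eta>0$ and $B=\eta+h^*T^{-1}h$. The function
$$
\zeta\mapsto L\bigl(B+\abs{S^{1/2}+\zeta S^{-1/2}g^*h}^2\bigr)
=L(B)+c\bigl((S^{1/2}+\zeta S^{-1/2}g^*h)B^{-1/2}\bigr)
$$
is subharmonic by Lemma~\ref{lem:det}(d). Its mean over the circle therefore dominates
its value at $0$. By \eqref{eq:square} this reads
$$
\int_\IT L(1+\eta+\abs{h+zg}^2)\,dz\ge L(\eta+S+h^*T^{-1}h).
$$
Letting $\eta\to0$ we obtain
$$
\int_\IT c(y+zx;V,W)\,dz\ge L(S)+\delta(S,h^*T^{-1}h).
$$
Here $L(S)=c(x;V,W)$. Furthermore $V_+=V^{1/2}TV^{1/2}$ and $W_+=W^{1/2}SW^{1/2}$, so that
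$y^*V_+^{-1}y=W^{1/2}h^*T^{-1}hW^{1/2}$. Hence
\[
\delta(S,h^*T^{-1}h)=\delta(W_+,y^*V_+^{-1}y)=c(y;V_+,W_+).\qedhere
\]
\end{proof}

\begin{Corollary}\label{cor:lower}
Every sequence $x$ in $\M$ satisfies
$$
\Gamma(x)\le\int_{\IT^N}c\Bigl(\sum z_nx_n\Bigr)\,dz .
$$
\end{Corollary}

\begin{proof}
Let $I_n=\int c(\sum_{m>n}z_mx_m;V_n,W_n)\,dz$. Lemma~\ref{lem:step}, applied to the
integral over $z_n$, gives $I_{n-1}\ge c(x_n;V_{n-1},W_{n-1})+I_n$. As $I_N=0$, summation
yields $I_0\ge\Gamma(x)$.
\end{proof}

\section{A noncommutative $L^p$-inequality in the case of tangent sequences}
\label{sec:Lp}

For the upper bound we remove the \emph{last} term of a sum. The weights which measure
this term belong to the past, so they cannot distinguish it from an interchangeable copy.

\begin{Proposition}\label{prop:upper}
Let $d$ and $e$ be tangent sequences in $\M$ and assume that $d$ is conditionally
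symmetric. Then
$$
c\Bigl(\sum d_n\Bigr)\le3\,\Gamma(e).
$$
\end{Proposition}

\begin{proof}
Let $V_n,W_n$ be the weights of $e$, and put $f_n=d_1+\dots+d_n$ and $f_0=0$. The operators
$f_{n-1}$, $V_{n-1}$ and $W_{n-1}$ belong to $\M_{n-1}$. By conditional symmetry and by
tangency, respectively,
\begin{align*}
c(f_{n-1}+d_n;V_{n-1},W_{n-1})&=c(f_{n-1}-d_n;V_{n-1},W_{n-1}),\\
c(d_n;V_{n-1},W_{n-1})&=c(e_n;V_{n-1},W_{n-1}).
\end{align*}
Parts (a) and (c) of Lemma~\ref{lem:det} now give
\begin{align*}
c(f_n;V_n,W_n)&\le c(f_{n-1}+d_n;V_{n-1},W_{n-1})\\
&\le c(f_{n-1};V_{n-1},W_{n-1})+c(e_n;V_{n-1},W_{n-1}).
\end{align*}
Summing over $n$ we find $c(f_N;V_N,W_N)\le\Gamma(e)$. By Lemma~\ref{lem:det}(b) and
\eqref{eq:Gamma},
\[
c(f_N)\le c(f_N;V_N,W_N)+L(V_N)+L(W_N)\le3\,\Gamma(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Let $d$ be conditionally symmetric. The truncation $x\mapsto x\,1_{[0,R]}(\abs{x})$ is odd
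and commutes with isomorphisms, so it preserves our hypotheses. It converges to $x$ in $L^p$ as
$R\to\infty$. We may therefore assume that $d$ and $e$ are bounded.
Proposition~\ref{prop:upper} and Corollary~\ref{cor:lower}, applied to $d/t$ and $e/t$, give
$$
c\Bigl(\frac1t\sum d_n\Bigr)\le3\int_{\IT^N}c\Bigl(\frac1t\sum z_ne_n\Bigr)\,dz
\qquad\text{for all }t>0 .
$$
We multiply by $t^{p-1}$ and integrate. For $p<2$ formula \eqref{eq:mellin} yields the second
inequality of the theorem, and the case $p=2$ follows by continuity. The first
inequality is the second one for the sequences $(z_nd_n)$ and $(z_ne_n)$ of
Example~\ref{ex:rotate}.
\end{proof}

\begin{Corollary}\label{cor:umd}
For $1\le p\le2$ every martingale difference sequence $d$ in $L^p(\M)$ satisfies
$\norm{\sum d_n}_p\le12\,\rnorm{d}_p$.
\end{Corollary}

\begin{proof}
We may assume that $\M=\M_N$. Take $d'$ from Lemma~\ref{lem:copies} and put $u=d-d'$.
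By Theorem~\ref{thm:tangent},
\begin{equation}\label{eq:u}
\rnorm{u}_p\le\rnorm{d}_p+\rnorm{d'}_p\le4\,\rnorm{d}_p .
\end{equation}
The sequence $u$ is conditionally symmetric and tangent to itself, and $Eu_n=d_n$. Hence
$\norm{\sum d_n}_p\le\norm{\sum u_n}_p\le3\rnorm{u}_p$.
\end{proof}

\begin{proof}[First part of the proof of Theorem~\ref{thm:main}]
The first inequality is Corollary~\ref{cor:umd} for the sequence $(\eps_nd_n)$. The second
follows from \eqref{eq:easy} and the triangle inequality, and the fourth is
\eqref{eq:signs}.
\end{proof}

The third inequality requires an actual splitting of the martingale, which we construct next.

\section{Adapted decompositions}
\label{sec:adapted}

We convert the weights into projections by Cuculescu's construction \cite{Cuc71}.
The point of the next lemma is that the trace which is lost is controlled by $L(V_N)$, and
not merely by $\tau(V_N-1)$.

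\begin{Lemma}\label{lem:cuculescu}
Let $1=V_0\le V_1\le\dots\le V_N$ be elements of $\M$. Put $q_0=1$ and
$$
q_n=q_{n-1}\,1_{[0,3]}(q_{n-1}V_nq_{n-1}).
$$
Then $(q_n)$ is a decreasing sequence of projections, $q_nV_nq_n\le3q_n$, and
$\tau(1-q_N)\le L(V_N)$.
\end{Lemma}

\begin{proof}
Only the last assertion needs a proof. For a projection $q$ and $A\ge1$ write
$L_q(A)=L(qAq+1-q)\ge0$, and denote by $(qAq)^{-1}$ the inverse in $q\M q$. The operator
$A^{1/2}(qAq)^{-1}A^{1/2}$ is a projection, and therefore $(qAq)^{-1}\le A^{-1}$. Using
\eqref{eq:delta} in $\M$ and in $q\M q$, we obtain for $B\ge0$
$$
L(A+B)-L(A)\ge L\bigl(1+B^{1/2}(qAq)^{-1}B^{1/2}\bigr)=L_q(A+B)-L_q(A).
$$
We apply this with $q=q_{n-1}$, $A=V_{n-1}$ and $A+B=V_n$. The operator
$q_{n-1}V_nq_{n-1}$ commutes with $q_n$ and is at least $3$ on the range of $q_{n-1}-q_n$.
As $\log3>1$, it follows that
\begin{align*}
L(V_n)-L(V_{n-1})&\ge L_{q_{n-1}}(V_n)-L_{q_{n-1}}(V_{n-1})\\
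&\ge\tau(q_{n-1}-q_n)+L_{q_n}(V_n)-L_{q_{n-1}}(V_{n-1}).
\end{align*}
Summation over $n$ gives $L(V_N)\ge\tau(1-q_N)+L_{q_N}(V_N)\ge\tau(1-q_N)$.
\end{proof}

\begin{Lemma}\label{lem:corner}
Let $x$ be a sequence in $\M$ with weights $V_n,W_n$. Let $q_n$ and $r_n$ be the
projections which Lemma~\ref{lem:cuculescu} associates with $(V_n)$ and $(W_n)$. Then
$$
\tau(1-q_N)\le\Gamma(x),\qquad\tau(1-r_N)\le\Gamma(x),\qquad
\sum_n\norm{q_nx_nr_n}_2^2\le9\,\Gamma(x).
$$
\end{Lemma}

\begin{proof}
The first two inequalities follow from \eqref{eq:Gamma}. The operators $q_nV_n^{1/2}$ and
$W_n^{1/2}r_n$ have norm at most $\sqrt3$, so
$\norm{q_nx_nr_n}_2^2\le9\,\tau(V_n^{-1}x_nW_n^{-1}x_n^*)$. With
$T=V_{n-1}^{-1/2}V_nV_{n-1}^{-1/2}$ we have
\begin{align*}
\tau(V_n^{-1}x_nW_n^{-1}x_n^*)&\le\tau(V_n^{-1}x_nW_{n-1}^{-1}x_n^*)
=\tau\bigl(V_n^{-1}(V_n-V_{n-1})\bigr)\\
&=\tau(1-T^{-1})\le L(T)=L(V_n)-L(V_{n-1}).
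\end{align*}
It remains to sum over $n$.
\end{proof}

\begin{Theorem}\label{thm:adapted}
Every sequence $x$ in $\M$ has a decomposition $x_n=a_n+b_n$ with the following properties.
\begin{enumerate}[(a)]
\item $a_n$ and $b_n$ lie in the $L^2$-space of the von Neumann algebra generated by
$x_1,\dots,x_n$.
\item For all $0<p<2$ simultaneously,
$$
\max\{\norm{a}_{r,p}^p,\norm{b}_{c,p}^p\}\le C_p\,\rnorm{x}_p^p,
\qquad C_p=\frac{\pi\,(10\cdot2^p-9)}{(1-2^{-p})\sin(\pi p/2)} .
$$
\item If $x$ is adapted and conditionally symmetric, then $a$ and $b$ are martingale
difference sequences.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For a fixed $p$, and apart from the value of the constant, (b) alone is the noncommutative
Khinchin inequality. It is due to Lust-Piquard and Pisier \cite{LPP91} for $p\ge1$ and to Pisier and
Ricard \cite{PR17} for $p<1$, and we do not use it. What is new is that (a) and (c) can be
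achieved at the same time when $p\le1$. The triangular splitting in Step~2 below is modeled on
the one of Randrianantoanina \cite{Ran05}, who takes the projections from the martingale itself.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{thm:adapted}]
\emph{Step 1. Projections at all scales.}
For $k\in\IZ$ let $\Gamma_k=\Gamma(2^{-k}x)$, and let $q_{k,n}$ and $r_{k,n}$ be the
projections of Lemma~\ref{lem:corner} for the sequence $2^{-k}x$. Put
$$
Q_{k,n}=\bigwedge_{j\ge k}q_{j,n},\qquad R_{k,n}=\bigwedge_{j\ge k}r_{j,n}.
$$
These projections increase with $k$ and decrease with $n$, and they belong to the von Neumann
algebra generated by $x_1,\dots,x_n$. They are equal to $1$ for large $k$, because the weights of
$2^{-k}x$ are at most $1+4^{-k}\sum\norm{x_n}^2$. By Lemma~\ref{lem:corner},
\begin{equation}\label{eq:scales}
\tau(1-Q_{k,N}),\ \tau(1-R_{k,N})\le\sum_{j\ge k}\Gamma_j,
\qquad
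\sum_n\norm{Q_{k,n}x_nR_{k,n}}_2^2\le9\cdot4^k\,\Gamma_k .
\end{equation}
Corollary~\ref{cor:lower} shows that $\Gamma_k\le\log\bigl(1+4^{-k}(\sum\norm{x_n})^2\bigr)$.
Hence $Q_{k,n}x_nR_{k,n}\to0$ in $L^2$ as $k\to-\infty$.

\emph{Step 2. The splitting.}
Define
$$
a_n=\sum_{j\in\IZ}(Q_{j,n}-Q_{j-1,n})\,x_nR_{j,n},\qquad
b_n=\sum_{j\in\IZ}Q_{j-1,n}\,x_n(R_{j,n}-R_{j-1,n}).
$$
Both series have orthogonal terms and converge in $L^2$. The sum of their $j$-th terms is
$Q_{j,n}x_nR_{j,n}-Q_{j-1,n}x_nR_{j-1,n}$, so $a_n+b_n=x_n$ by Step~1. Property (a) is
clear.

Suppose that $x$ is adapted and that an isomorphism $\theta$ fixes $\M_{n-1}$ and maps $x_n$ to $-x_n$.
At every scale $\theta$ fixes the weights with index at most $n$. It therefore fixes $Q_{j,n}$ and
$R_{j,n}$, and $\theta(a_n)=-a_n$. For $y\in\M_{n-1}$ we get
$\tau(ya_n)=\tau(\theta(ya_n))=-\tau(ya_n)$, that is, $E_{n-1}a_n=0$. The same holds for
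$b_n$, which proves (c).

\emph{Step 3. The square functions.}
Let $S=(\sum a_na_n^*)^{1/2}$ and fix $k$. We have
$$
Q_{k,n}a_n=\sum_{j\le k}(Q_{j,n}-Q_{j-1,n})\,(Q_{k,n}x_nR_{k,n})\,R_{j,n},
$$
and so $\norm{Q_{k,n}a_n}_2\le\norm{Q_{k,n}x_nR_{k,n}}_2$ by orthogonality. Write
$Q=Q_{k,N}$. Since $Q\le Q_{k,n}$, it follows from \eqref{eq:scales} that
$$
\tau(QS^2Q)=\sum_n\norm{Qa_n}_2^2\le9\cdot4^k\,\Gamma_k .
$$
The projection $P=1_{(2^k,\infty)}(S)$ satisfies $\tau(P)\le\tau(1-Q)+\tau(P\wedge Q)$ and
$4^k\tau(P\wedge Q)\le\tau((P\wedge Q)S^2)\le\tau(QS^2Q)$. Therefore
$$
\tau\bigl(1_{(2^k,\infty)}(S)\bigr)\le\sum_{j\ge k}\Gamma_j+9\,\Gamma_k .
$$
Integrating the distribution function of $S$ we obtain
$$
\norm{S}_p^p\le\sum_k\bigl(2^{(k+1)p}-2^{kp}\bigr)\Bigl(\sum_{j\ge k}\Gamma_j+9\,\Gamma_k\Bigr)
=(10\cdot2^p-9)\sum_k2^{kp}\,\Gamma_k .
$$
By Corollary~\ref{cor:lower} we have $\Gamma_k\le\int c(t^{-1}\sum z_nx_n)\,dz$ for
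$2^{k-1}\le t\le2^k$. The integral of $t^{p-1}$ over this interval is
$2^{kp}(1-2^{-p})/p$. Thus \eqref{eq:mellin} gives
$$
\sum_k2^{kp}\,\Gamma_k\le\frac{\pi}{(1-2^{-p})\sin(\pi p/2)}\,\rnorm{x}_p^p ,
$$
and this is (b) for $a$. The estimate for $b$ follows in the same way from the identity
\[
b_nR_{k,n}=\sum_{j\le k}Q_{j-1,n}\,(Q_{k,n}x_nR_{k,n})\,(R_{j,n}-R_{j-1,n}).\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
For fixed $N$, both $\norm{d}_{H^1}$ and $\rnorm{d}_1$ are norms dominated by
$\sum\norm{d_n}_1$. Approximating $\sum d_n$ in $L^1$ by elements of $\M_N$, we may
assume that $d$ is bounded and that $\M=\M_N$. Let $u=d-d'$ be the conditionally symmetric
sequence of Lemma~\ref{lem:copies}. Since $C_1=22\pi$, Theorem~\ref{thm:adapted} and
\eqref{eq:u} provide martingale difference sequences $a,b$ for the filtration $(\Mt_n)$ with $u=a+b$
and
$$
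\norm{a}_{r,1}+\norm{b}_{c,1}\le44\pi\,\rnorm{u}_1\le176\pi\,\rnorm{d}_1 .
$$
Then $d_n=Eu_n=Ea_n+Eb_n$. By Lemma~\ref{lem:copies}(b) the sequences $(Ea_n)$ and $(Eb_n)$
are adapted to $(\M_n)$. They are martingale difference sequences because
$\M_{n-1}\subseteq\Mt_{n-1}$. Row and column norms are $L^1$-norms of matrices over $\Mt$,
so $E$ does not increase them. This proves the third inequality.

For an infinite martingale we apply the inequalities to the segments
$(d_n)_{N'<n\le N}$. They show that the partial sums form a Cauchy sequence in $H^1$ if and
only if $\sum\eps_nd_n$ is a Cauchy series in $L^1$ uniformly in the signs. The latter is
unconditional convergence.
\end{proof}

The dual of $H^1$ is the noncommutative space $BMO$ \cite{PX97}. By duality we find that its
elements are represented by a single sequence whose row and column square functions are
both bounded.

\begin{Corollary}
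For every functional $\varphi$ of norm one on $H^1$ there are $y_1,y_2,\ldots\in\M$ such that
$\varphi(d)=\sum\tau(y_nd_n)$ for all finite martingale difference sequences $d$, and
$$
\max\Bigl\{\Norm{\sum y_n^*y_n},\Norm{\sum y_ny_n^*}\Bigr\}\le(176\pi)^2 .
$$
\end{Corollary}

\begin{proof}
On the space of all finite sequences in $L^1(\M)$ consider the norm
$\inf\{\norm{a}_{r,1}+\norm{b}_{c,1}:x=a+b\}$, with no restriction on $a$ and $b$. By
\eqref{eq:easy} and Theorem~\ref{thm:main}, $\varphi$ is bounded by $176\pi$ for this
norm. We extend it by the Hahn--Banach theorem. The extension is bounded both on rows and on
columns, and the dual norms are the operator norms of the column and the row
with entries $y_n$.
\end{proof}

\section{Appendix: Decoupling in the Trace Class}

Let $(d_n)$ be strongly measurable random variables with values in a quasi-Banach space,
adapted to a classical filtration $(\F_n)$. A \emph{decoupled tangent sequence} consists of
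random variables $e_1,\dots,e_N$ on an extension of the probability space which are
conditionally independent given $\F_N$, and such that the law of $e_n$ given $\F_N$ is the law of
$d_n$ given $\F_{n-1}$, see \cite{KW92,CV11}. In the next theorem $L^p(\N)$ denotes
Haagerup's $L^p$-space. It includes the Schatten classes and, for $p=1$, the duals of
$C^*$-algebras.

\begin{Theorem}\label{thm:decoupling}
Let $\N$ be an arbitrary von Neumann algebra and let $0<p\le1$. Let $(d_n)$ be an adapted
sequence of $p$-integrable random variables with values in $L^p(\N)$ and let $(e_n)$ be a
decoupled tangent sequence. Then
$$
\IE\Norm{\sum d_n}_p^p\le\Bigl(1+\frac{12}{2^p-1}\Bigr)\,\IE\Norm{\sum e_n}_p^p .
$$
If $p=1$ and $(d_n)$ is a martingale difference sequence, then for independent symmetric
signs $\eps_n$ which are independent of $(d_n)$,
$$
\IE\Norm{\sum d_n}_1\le24\,\IE\Norm{\sum\eps_nd_n}_1 .
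$$
\end{Theorem}

\begin{proof}
Assume first that $\N$ has a faithful normal tracial state, and put
$\M=L^\infty(\Omega)\bar\otimes\N$. The second inequality follows from
Corollary~\ref{cor:umd} and \eqref{eq:signs}. For the first one let $(e_n')$ be another decoupled tangent
sequence, conditionally independent of $(e_n)$ given $\F_N$. Let $\mathcal G_n$ be generated
by $\F_n$ and by the $e_m,e_m'$ with $m\le n$. Given $\mathcal G_{n-1}$, the variables
$d_n,e_n,e_n'$ are independent and identically distributed. By Example~\ref{ex:classical}
the sequence $d-e$ is conditionally symmetric and tangent to $e'-e$. The law of $e'-e$ is
invariant under changes of signs. Hence Theorem~\ref{thm:tangent} and \eqref{eq:signs} give
$$
\IE\Norm{\sum(d_n-e_n)}_p^p\le\frac{6}{2^p-1}\,\IE\Norm{\sum(e_n'-e_n)}_p^p
\le\frac{12}{2^p-1}\,\IE\Norm{\sum e_n}_p^p ,
$$
and the claim follows by subadditivity.

For general $\N$ it suffices to consider random variables with finitely many values. In the
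first inequality one composes $d_n$ and $e_n$ with the same finitely valued approximation of the
identity map, and in the second one approximates by simple martingales. Both inequalities
thus depend only on the finite dimensional subspaces of $L^p(\N)$. By Haagerup's reduction
theorem \cite{HJX10}, each of these embeds almost isometrically into the $L^p$-space of a von
Neumann algebra with a faithful normal tracial state. For the Schatten classes, matrix algebras
suffice.
\end{proof}

\begin{Remark}
The second inequality is the randomized martingale inequality of Garling \cite{Gar90}, often
called $\mathrm{UMD}^-$, in its form for first moments. Cox and Veraar \cite{CV11} proved
that if a quasi-Banach space satisfies the decoupling inequality for moments of one order,
then it does so for all orders in $(0,\infty)$, and the upper Burkholder--Davis--Gundy
inequality holds for its stochastic integrals. Their theory therefore applies to the trace class.
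\end{Remark}

\end{document}
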